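\documentclass[10pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb, fullpage, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cS{\mathcal{S}}
\def\cW{\mathcal{W}}
\def\d{\,\textnormal{d}}

\begin{document}
\title{Square Differences and Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We show that if $A\subseteq\{1,2,\dots,N\}$ has no three elements whose pairwise differences are all perfect squares, then $|A|\leq N^{1-(\log\log N)^{-300}}$ for large $N$. This almost power saving is beyond Behrend's barrier, which obstructs any argument using a fixed finite list of Pythagorean triples and their dilates. The proof combines the circle method, with sieved inputs, and an entropy increment.
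\end{abstract}
\maketitle
\setlength{\parskip}{6pt}

\section{Introduction}

\subsection{Background} Furstenberg \cite{Furst} and S\'ark\"ozy \cite{Sark} proved that a subset of $[1,N]=\{1,\dots,N\}$ with no nonzero square difference has size $o(N)$. In other words, the graph joining two integers when they differ by a square has an edge inside every dense set. The next question is how large a set must be to contain a triangle of this graph. We call integers $x_0<x_1<x_2$ a \textit{square triangle} if $x_1-x_0$, $x_2-x_1$ and $x_2-x_0$ are all perfect squares. Since $x,\,x+16n^2,\,x+25n^2$ is one, the theorem of Bergelson and Leibman \cite{BL} shows that a set without square triangles also has size $o(N)$.

\subsection{Improvements and extensions} For a single square difference, S\'ark\"ozy's bound was improved by Pintz, Steiger and Szemer\'edi \cite{PSS}, by Bloom and Maynard \cite{BM}, and by Green and Sawhney \cite{GS}, who reached density $\exp(-c\sqrt{\log N})$. A recent preprint of OpenAI \cite{OAI} obtains a power saving.

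\noindent For triangles, the only bounds we know of come from one-parameter polynomial progressions. Prendiville's theorem \cite{Pren}, applied to the family above, gives density $(\log\log N)^{-c}$. The family $x,\,x+4n^6,\,x+n^4(n^2+1)^2$ has distinct degrees, so it is covered by the work of Peluse \cite{Pel} and its refinement by Shao and Wang \cite{SW}, which gives density $(\log N)^{-c}$.

\subsection{Main result} We come within a power of $\log\log N$, in the exponent, of a power saving.

\begin{theorem}\label{main} If $N$ is sufficiently large and $A\subseteq[1,N]$ contains no square triangle, then
$$\frac{|A|}{N}\leq\exp\Big(-\frac{\log N}{(\log\log N)^{300}}\Big).$$
\end{theorem}

\noindent \textit{Remark on constants.} We have not tried to optimize the exponent $300$. The letter $C$ denotes a constant which may change from line to line. It and all constants implied by $\ll$ are absolute.

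\subsection{Motivation from Gauss sum estimates} We count the triangles
\begin{equation}\label{param}(x,\ x+F_1^2,\ x+F_2^2),\qquad F_0=m^2-n^2,\quad F_1=2mn,\quad F_2=m^2+n^2,\end{equation}
whose third difference is $F_0^2$. If we discard the inputs with $p\mid F_0F_1F_2$, the local factor at $p$ depends only on residues modulo $p$ and exhibits square root cancellation. This device of sieving the inputs is due to Balog, Pelik\'an, Pintz and Szemer\'edi \cite{BPPS}, and was applied in several variables by Lyall and Rice \cite{LR}.

\noindent For a set of density $e^{-L}$, a gain of $p^{-1/2}$ allows the primes $p>L^2$ to be treated by a level-$d$ inequality, as in \cite{GS}. Our version follows the moment method for global functions of Keevash, Lifshitz, Long and Minzer \cite{KLLM} and Keller, Lifshitz and Marcus \cite{KLM}. At the remaining primes we do not try to make the set uniform. Instead we pass to a weighted subset on which revealing some residues says little about the others, in the spirit of the pinning lemmas of Montanari \cite{Mont} and Raghavendra and Tan \cite{RT}. We then expand around the product of its marginals, and square root cancellation is just enough for this expansion to converge. We make no use of \cite{OAI}.

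\subsection{Lower bounds and conjectures} The dilates of one square triangle all solve an equation $ax_0+bx_2=(a+b)x_1$ with $a,b>0$. By Behrend's construction \cite{Beh}, finitely many shapes can therefore be avoided with density $\exp(-O(\sqrt{\log N}))$, and Theorem \ref{main} needs the whole family (\ref{param}). Krachun \cite{Kra} has constructed sets of size $N^{3/4+c}$ with no square difference, hence with no square triangle. We expect an upper bound $N^{1-c}$, but we do not prove this.

\section{Preliminaries}

\subsection{Preliminary notation} We fix a large $N$ and let
$$\ell=\log\log N,\quad L=\Big\lceil\frac{\log N}{\ell^{300}}\Big\rceil,\quad M=\ell^{10},\quad\lambda=M^{-20},\quad P=M^4L^2,\quad\theta=\frac1{\log P},\quad Q=e^{M^7L}.$$
Thus $\log P\asymp\ell$ and $\exp(M^{10}L)=N^{o(1)}$. A prime is \textit{tiny} if $p\leq M^{10}$, \textit{small} if $M^{10}<p\leq P$, and \textit{large} if $p>P$. We note that
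\begin{equation}\label{psum}\sum_{p\text{ small}}p^{-1/2}\ll M^2L.\end{equation}
A natural number $q$ is \textit{admissible} if it is divisible by no tiny prime and by no square of a small prime, and $q^+$ denotes its largest divisor composed of large primes. Sums over moduli run over admissible numbers. We define multiplicative functions $t$ and $\kappa$ by
$$t(p^e)=\frac{M}{\sqrt{\min\{p,P\}}},\qquad\kappa(p^e)=\min\{1,(P/p^e)^{1/10}\},$$
and write $t(U)=\prod_{p\in U}t(p)$ for a set $U$ of primes. As usual $e(x)=e^{2\pi ix}$, and $\omega(q)$ and $\Omega(q)$ count prime factors without and with multiplicity. Averages $\E$ and norms on $\Z/q\Z$, $\Z_p$ and $\widehat\Z=\prod_p\Z_p$ refer to Haar probability measure.

\subsection{Trilinear forms} We identify a function $T$ on $(\Z/q\Z)^3$ with the form $T(f_0,f_1,f_2)=\E\,T(x_0,x_1,x_2)\prod_if_i(x_i)$. For measures $\mu_i$ on $\Z$ we write $T(\mu_0,\mu_1,\mu_2)=\int T\d\mu_0\d\mu_1\d\mu_2$.

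\noindent Given a trilinear form $T$ on Hilbert spaces $H_0,H_1,H_2$ and $\{i,j,l\}=\{0,1,2\}$, let $\|T\|_{(i)}$ be its norm as a bilinear form on $H_i\times(H_j\otimes H_l)$. Let $\|T\|_*$ be the infimum of $\sum_i\|T_i\|_{(i)}$ over decompositions $T=T_0+T_1+T_2$. Composing with an operator in one variable multiplies this norm by at most the operator norm.

\begin{lemma}\label{tensor} We have $|(\bigotimes_pT_p)(f_0,f_1,f_2)|\leq\prod_p\|T_p\|_*\prod_i\|f_i\|$.
\end{lemma}

\begin{proof} Each norm $\|\cdot\|_{(i)}$ is multiplicative under tensor products. After expanding, we may thus assume that there are three factors $T_0,T_1,T_2$ with $\|T_i\|_{(i)}\leq1$. Apply $T_i$, as an operator from its $i$th space to the tensor product of the other two, to the corresponding factor of $f_i$. What remains is a trace $\operatorname{tr}(B_0B_1B_2)$, where $B_i$ has Hilbert--Schmidt norm at most $\|f_i\|$.
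\end{proof}

\subsection{Local densities}\label{loc} Let $k=\lceil M^5L\rceil$. By the pigeonhole principle, some interval $[z,(1+1/k)z]\subseteq[P^{10},3P^{10}]$ contains a set $\cW$ of at least $P^9$ primes. Let $I,J$ be uniformly random disjoint $k$-element subsets of $\cW$. They are needed only for the minor arcs. Any set $U$ of primes lies in $I\cup J$ with probability at most $P^{-8|U|}$. We define $\cA_p\subseteq\Z_p^2$ by the conditions
\begin{itemize}
\item $p\nmid F_0F_1F_2$, if $p$ is small;
\item $p\nmid\gcd(m,n)$, if $p$ is large, with in addition $p\mid m$ if $p\in I$, and $p\mid n$ if $p\in J$.
\end{itemize}
The Jacobian of any two of the forms $F_i$ is $\pm4$ times the third, so $\Phi=(F_1^2,F_2^2)$ has Jacobian $\pm16F_0F_1F_2$. For tiny $p$ we may therefore fix a compact open neighborhood $\cA_p$ of $(2,1)$ whose uniform measure is carried by $\Phi$ to that on $(16,25)+p^{e_p}\Z_p^2$. For $p\geq7$ we take the class of $(2,1)$ modulo $p$, with $e_p=1$. We put $w=\prod_{p\text{ tiny}}p^{e_p}$, so that $\log w\ll M^{10}$.

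\noindent If $p$ is not tiny, let $K_{p^e}$ be the density on $(\Z/p^e\Z)^3$ of the triple (\ref{param}), where $x\in\Z_p$ and $(m,n)\in\cA_p$ are uniform. Let $Y_{p^e}=K_{p^e}-K_{p^{e-1}}$, with $K_1=1$, and let
$$X_d=\E_{I,J}\prod_{p^e\|d}Y_{p^e}.$$
By translation invariance, $Y_{p^e}(f_0,f_1,f_2)=0$ whenever two of the $f_i$ are constant.

\begin{lemma}\label{local} If $p$ is small, then $K_p\ll1$, $\|Y_p\|_*\ll p^{-1/2}$, and $Y_{p^e}=0$ for $e\geq2$. If $U$ is a finite set of large primes, then
\begin{equation}\label{largep}\E_{I,J}\prod_{p\in U}\sum_{e\geq1}(e+1)^3p^{e\theta}\kappa(p^e)^{-3/2}\|Y_{p^e}\|_*\leq(CP^{-1/2})^{|U|}.\end{equation}
\end{lemma}

\begin{proof} First consider the inputs with $p\nmid F_0F_1F_2$. By Hensel's lemma the resulting density depends only on residues modulo $p$, and by B\'ezout's theorem it is bounded. Its Fourier coefficients, indexed by $\xi_0+\xi_1+\xi_2=0$, thus have square sum $O(1)$. By homogeneity they are invariant under dilation by nonzero fourth powers, so those with a given $\xi_i\neq0$ have square sum $O(1/p)$. For a translation invariant form, $\|\cdot\|_{(i)}^2$ is the largest square sum with $\xi_i$ fixed. Separating the terms with $\xi_0\neq0$ from those with $\xi_0=0\neq\xi_1$ proves the first assertion.

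\noindent For large $p$ we must also consider the inputs with $p\mid F_i$, in which case the other two forms are units. On each class of $(m,n)$ modulo $p$, the Jacobian formula shows that $F_i$ is uniform on $p\Z_p$, while any one other form is independent of it and uniform on a class modulo $p$. Hence one difference in the triple is the square of a uniform element of $p\Z_p$. A second difference is independent of the first, and has a bounded density which depends only on its residue modulo $p$.

\noindent By the evaluation of Gauss sums, the first difference has Fourier coefficients of size at most $\min\{1,p^{1-e/2}\}$ at conductor $p^e$. The second has coefficients of bounded square sum. These inputs therefore give $\|Y_{p^e}\|_*\ll\min\{1,p^{1-e/2}\}$, which is our bound for $p\in I\cup J$. For other large $p$ they have probability $O(1/p)$, so $\|Y_{p^e}\|_*\ll p^{-e/2}$. The sum over $e$ in (\ref{largep}) is $O(P^4)$ in the former case and $O(P^{-1/2})$ in the latter, and (\ref{largep}) follows.
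\end{proof}

\noindent The following crude estimate disposes of large moduli. Suppose that for each small $p$ we have at most $15$ functions $T_p$ on $(\Z/p\Z)^3$, each with $\|T_p\|_*\ll p^{-1/2}$. By a \textit{term of modulus} $d$ we mean a product $T=X_{d^+}\prod_{p\mid d,\ p\text{ small}}T_p$.

\begin{lemma}\label{crude} For $f_0,f_1,f_2\in L^2(\widehat\Z)$, the sum of $d^\theta|T(f_0,f_1,f_2)|$ over all terms is at most $e^{CM^2L}\prod_i\|f_i\|_2$.
\end{lemma}

\begin{proof} Decompose $f_i=\sum_Uf_{i,U}$ orthogonally, where $f_{i,U}$ has mean zero in each large prime of $U$ and does not depend on the other large primes. By Lemmas \ref{tensor} and \ref{local} and (\ref{psum}), the sum is at most
$$e^{CM^2L}\sum(CP^{-1/2})^{|U_0\cup U_1\cup U_2|}\prod_i\|f_{i,U_i}\|_2,$$
taken over triples in which no prime occurs exactly once. For nonnegative unit vectors $a,b,c\in\R^2$ and $s=\max\{a_1,b_1,c_1\}$,
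$$a_0b_0c_0+\tfrac18(a_0b_1c_1+a_1b_0c_1+a_1b_1c_0+a_1b_1c_1)\leq\sqrt{1-s^2}+s^2/2\leq1.$$
This form has nonnegative coefficients, so the inequality can be applied one prime at a time.
\end{proof}

\noindent We apply this to a measure $\mu$ on $[1,N']$ by replacing it with $\sum_\xi\widehat\mu(\xi)e(\xi x)$, where $\widehat\mu(\xi)=\sum_x\mu(x)e(-\xi x)$ and $\xi$ runs over the rationals modulo $1$ with denominator up to some $Q_0\leq\sqrt{N'}$. Terms of modulus at most $Q_0$ are unaffected. If $|\mu(x)|\leq B/N'$, this function has $L^2$ norm $O(B)$ by the large sieve.

\section{Reduction to Three Key Lemmas}

\subsection{The lemmas} Three measures on $[1,N']$ are \textit{aligned} if they are supported in $(0,\frac1{10}N']$, $(\frac4{10}N',\frac5{10}N']$ and $(\frac9{10}N',N']$ respectively, and in classes $a$, $a+16$ and $a+25$ modulo $w$ for some $a$. Given a measure $\nu$, let $\nu^{u,a}$ be $u$ times its restriction to the class $a$ modulo $u$.

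\noindent Suppose that probability densities $\pi_p$ on $\Z/p\Z$ are given for the small primes. For a positive measure $\mu$, let $\pi'_p$ be the density modulo $p$ of its normalization, and let
$$\Delta_u(\mu)=\sum_{p\text{ small},\ p\nmid u}\E\,\pi_p'\log(\pi'_p/\pi_p).$$
Each summand is nonnegative and convex in $\pi'_p$. The first lemma is the entropy increment.

\begin{lemma}\label{reg} Suppose $A\subseteq[1,N]$ and $|A|\geq e^{-L}N$. There are $N'\geq N^{9/10}$, a set $A'=\{x\in[1,N']:x_0+q^4x\in A\}$, probability densities $\pi_p\leq p^{C\lambda}$, and aligned positive measures $\nu_0,\nu_1,\nu_2$ on $A'$ with the following properties. Each $\nu_i$ has mass at least $1/2$ and satisfies $\nu_i(x)\leq e^{3L}/N'$. If $u\leq e^{M^9L}$ is admissible and $\nu_i^{u,a}$ has mass $G>0$, then
\begin{equation}\label{pin}G\leq2u^{C\lambda}\qquad\text{and}\qquad G\,\Delta_u(\nu_i^{u,a})\leq\Gamma G\big(1+C\lambda\log u+\log(1/G)\big)+e^{-L/2},\end{equation}
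where $\Gamma$ is a fixed constant multiple of $\ell$.
\end{lemma}

\noindent In particular $\pi_p\leq2$ and $\|\pi_p-1\|_2^2\ll\lambda\ell$. To expand around the densities $\pi_p$, we define
$$\varphi_p(x;y)=p1_{x\equiv y\,(p)}-\pi_p(y)\quad(p\text{ small}),\qquad\varphi_{p^e}(x;y)=p^e1_{x\equiv y\,(p^e)}-p^{e-1}1_{x\equiv y\,(p^{e-1})}\quad(p\text{ large}),$$
and $\varphi_q=\prod_{p^e\|q}\varphi_{p^e}$. Each factor has mean zero in $y$. We put
$$f_{i,q}(y)=\int\varphi_q(x;y)\d\nu_i(x),\qquad A_i(U)^2=\sum_{\substack{q\leq Q\\ \{p\,:\,p\mid q\}=U}}\kappa(q)\|f_{i,q}\|_2^2.$$

\begin{lemma}\label{level} For the measures of Lemma \ref{reg} and every set $T$ of primes,
$$\sum_{U\cap T=\emptyset}t(U)A_i(T\cup U)^2\ll C^{|T|}\ell^2.$$
\end{lemma}

\noindent The third lemma is the output of the circle method, and is proved in Appendix \ref{apx}.

\begin{lemma}\label{circle} Suppose $N'\geq N^{9/10}$ and $A'\subseteq[1,N']$ has no square triangle. If $\mu_0,\mu_1,\mu_2$ are aligned signed measures on $A'$ with $|\mu_i(x)|\leq e^{M^4L}/N'$, then
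$$\Big|\sum_{d\leq Q}X_d(\mu_0,\mu_1,\mu_2)\Big|\leq e^{-M^4L}.$$
\end{lemma}

\subsection{Proof that the lemmas imply Theorem \ref{main}} Suppose that $A$ has no square triangle and $|A|\geq e^{-L}N$. Apply Lemma \ref{reg}, noting that $A'$ has no square triangle either. We abbreviate $T(\nu_0,\nu_1,\nu_2)$ to $T(\nu)$.

\noindent We first adjust the local densities so that their linear parts around $\pi_p$ almost vanish. For small $p$, let $h_{i,p}$ be the function representing the linear form obtained from $Y_p$ by placing $\pi_p$ in the two slots other than $i$. By Lemma \ref{local}, $\|h_{i,p}\|_2\ll p^{-1/2}$ and $\|h_{i,p}\|_\infty\ll\|\pi_p-1\|_1=o(1)$. Define
$$1+g_{i,p}=\frac1{1+h_{i,p}},\qquad K_p^\sharp(x_0,x_1,x_2)=K_p(x_0,x_1,x_2)\prod_i\big(1+g_{i,p}(x_i)\big).$$
Expanding, $K^\sharp_p-1$ is a sum of $15$ functions with $\|\cdot\|_*\ll p^{-1/2}$. Hence $c_p=K_p^\sharp(\pi_p,\pi_p,\pi_p)=1+O(p^{-1/2})$. Moreover,
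\begin{equation}\label{lin}|K^\sharp_p(f,\pi_p,\pi_p)|\ll p^{-1}\|f\|_2\quad\text{if }\E f=0,\end{equation}
and likewise in the other slots. Indeed, $\pi_{j,p}=(1+g_{j,p})\pi_p$ is within $O(p^{-1/2})$ of $\pi_p$ in $L^2$. So $K_p(\cdot,\pi_{1,p},\pi_{2,p})$ is represented by $(\E\pi_{1,p})(\E\pi_{2,p})(1+h_{0,p})$, up to an $L^2$ error $O(1/p)$, and this main term is orthogonal to $(1+g_{0,p})f$.

\noindent Now apply Lemma \ref{circle} to $\mu_i=\nu_i\sum_{|U_i|\leq M^3L}\prod_{p\in U_i}g_{i,p}$, where $U_i$ runs over sets of small primes. We compare the resulting sum with
$$Z=\sum_{d\leq Q}\Big(X_{d^+}\prod_{p\mid d,\ p\text{ small}}(K_p^\sharp-1)\Big)(\nu).$$
Both are sums of terms built from the $15$ functions above. A term occurring in only one of them has modulus at most $Q^2$, and its modulus either exceeds $Q$ or has more than $M^3L$ prime factors. Lemma \ref{crude} therefore gives
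\begin{equation}\label{upper}|Z|\leq e^{-M^4L}+2^{-\theta M^3L}e^{CM^2L}\leq e^{-M^{5/2}L}.\end{equation}

\noindent To bound $Z$ from below, let $X'_d=X_{d^+}\prod_{p\mid d,\ p\text{ small}}(K^\sharp_p-c_p)$. We claim that
\begin{equation}\label{fine}\sum_{1<d\leq Q}2^{\omega(d)}d^\theta|X'_d(\nu)|\ll\ell^{-2}.\end{equation}
Granting this, write $K_p^\sharp-1=(K^\sharp_p-c_p)+(c_p-1)$ to get
$$Z=\sum_{d\leq Q}X'_d(\nu)\sum_{v\leq Q/d,\ (v,d)=1}\ \prod_{p\mid v}(c_p-1),$$
where $v$ is a product of distinct small primes. By Rankin's trick and (\ref{psum}), the inner sum is $\prod_{p\nmid d}c_p+O((d/Q)^\theta e^{CM^2L})$. Since $X_1'(\nu)\geq1/8$, we obtain from (\ref{fine}) that
$$Z\geq\Big(\frac18-o(1)\Big)\prod_pc_p-Q^{-\theta}e^{CM^2L}\geq e^{-CM^2L},$$
which contradicts (\ref{upper}).

\noindent It remains to prove (\ref{fine}). The density of a point mass at $x$ is $\pi_p+\varphi_p(x;\cdot)$ modulo a small prime, and $1+\sum_{j=1}^e\varphi_{p^j}(x;\cdot)$ modulo a large prime power. This expresses $X'_d(\nu)$ as a sum of forms in the functions $f_{i,q_i}$ with $q_i\mid d$, where every prime dividing $d$ divides some $q_i$. By Lemmas \ref{tensor} and \ref{local} and (\ref{lin}), the left side of (\ref{fine}) is at most a weighted sum of $A_0(U_0)A_1(U_1)A_2(U_2)$ over sets which are not all empty. A prime in two or three of the sets has weight $Ct(p)/M$. A prime in exactly one must be small, and has weight $C/p$.

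\noindent Multiply the weight of every prime by $\sqrt M=\ell^5$. It suffices to show that the new sum is $O(\ell^3)$. Write $t'(p)=Ct(p)/\sqrt M$, and fix the set $T$ of primes lying in all three sets. We treat the primes in exactly one set by Cauchy--Schwarz, using $\sum_{p\text{ small}}M/(p^2t'(p))\ll1$. We treat those in exactly two by the inequality $|\operatorname{tr}(B_0B_1B_2)|\leq\prod\|B_i\|_{\mathrm{HS}}$. The contribution of $T$ is then
$$\ll t'(T)\,b_0(T)b_1(T)b_2(T),\qquad b_i(T)^2=\sum_{U\cap T=\emptyset}3^{|U|}t'(U)A_i(T\cup U)^2.$$
Lemma \ref{level} gives $b_2(T)\ll C^{|T|}\ell$, and also
$$\sum_TC^{|T|}t'(T)b_i(T)^2\leq\sum_Ut(U)A_i(U)^2\ll\ell^2.$$
One more application of Cauchy--Schwarz proves (\ref{fine}). \qed

\section{The Entropy Increment: Proof of Lemma \ref{reg}}

\noindent Consider a progression $\mathcal P\subseteq[1,N]$ of length at least $\sqrt N$ whose step is a fourth power, and a probability measure $\nu$ on $A\cap\mathcal P$. Identify $\mathcal P$ with $[1,|\mathcal P|]$, let $\rho=|\mathcal P|\nu$, let $\pi_p$ be the density of $\nu$ modulo $p$, and put
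$$D=\lambda^{-1}\log\int\rho^\lambda\d\nu\geq0,\qquad\Psi=\sum_{p\text{ small}}\E\,\pi_p\log\pi_p\geq0.$$
We restrict attention to pairs with $D\leq10L$, and first show that these satisfy $\Psi\ll\ell L$.

\noindent Let $\psi_p=\log((1+\pi_p)/2)$ and $\psi=\sum_p(\psi_p-\E\psi_p)$. Pointwise, $\psi_p^2\ll(\pi_p-1)\psi_p\asymp\pi_p\log\pi_p-\pi_p+1$. Hence $\int\psi\d\nu\asymp\Psi$ and $\sum_p\E\psi_p^2\ll\Psi$. On expanding the power, the $2L$th moments of $\psi$ on $\mathcal P$ and on $\widehat\Z$ differ by at most $P^{CL}/\sqrt N\leq1$. Also $\|\rho\|_{2L/(2L-1)}\leq e^{D/2L}\ll1$. By the inequalities of H\"older and Bernstein, $\Psi\ll\sqrt{L\Psi}+L\log P$. Thus $\Psi\leq\Gamma L$ with $\Gamma=C\ell$.

\noindent Now choose $(\mathcal P,\nu)$ to maximize
$$\Psi/\Gamma-D+\lambda\log|\mathcal P|.$$
Comparison with the uniform measure on $A$ shows that $D\leq2L$ and $N'=|\mathcal P|\geq Ne^{-2L/\lambda}\geq N^{9/10}$. In particular, we may vary $\nu$ freely on its support. With $V=\rho^\lambda e^{-\lambda D}$, which has $\nu$-mean $1$, the first order condition reads
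\begin{equation}\label{EL}\sum_{p\text{ small}}\log\pi_p(x)=\Psi+\Gamma(1+1/\lambda)(V(x)-1)\quad\text{whenever }\nu(x)>0.\end{equation}
It follows that $V\leq P$, so $\rho\leq P^{1/\lambda}e^{2L}$.

\noindent Let $u\leq e^{M^{10}L}$ be any natural number. Let $\mathcal P'$ be the intersection of a class $a$ modulo $u^4$ with either $[1,N']$ or one of its ten tenths. Let $\nu'$ be $\nu$ conditioned on $\mathcal P'$, let $G=\nu(\mathcal P')N'/|\mathcal P'|$, and let $y=\int V\d\nu'$. Rescaling $\mathcal P'$ only permutes the classes modulo each $p\nmid u$. Hence, by (\ref{EL}), the pair $(\mathcal P',\nu')$ has
$$D'=D-\log G+\frac{\log y}\lambda,\qquad\Psi'\geq\Psi+\Delta_u(\nu')+\Gamma\Big(1+\frac1\lambda\Big)(y-1)-\sum_{p\mid u,\ p\text{ small}}\log\pi_p(a).$$
If $G\geq e^{-L}$, then $D'\leq10L$ and this pair is a competitor. Since $(1+1/\lambda)(y-1)-\lambda^{-1}\log y\geq-\lambda$ for all $y>0$, maximality gives
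$$\Delta_u(\nu')/\Gamma+\log G\leq C\lambda\log(2u)+\Gamma^{-1}\sum_{p\mid u,\ p\text{ small}}\log\pi_p(a).$$
If $\pi_p(a)\geq1$, take $u=p$, the whole interval, and the heaviest class modulo $p^4$ above $a$. This shows that $\pi_p\leq p^{C\lambda}$. The last sum can then be absorbed, and we conclude that
\begin{equation}\label{pin2}G\leq(2u)^{C\lambda},\qquad G\Delta_u(\nu')\leq\Gamma G\big(C\lambda\log(2u)+\log(1/G)\big)+e^{-L/2}.\end{equation}
These inequalities also hold if $G<e^{-L}$, because $\nu'\leq20u^4\nu/G$ implies $\Delta_u(\nu')\leq P\log(20u^4/G)$.

\noindent For a tenth, replacing $N'/|\mathcal P'|$ by $10u^4$ in the definition of $G$ changes $G$ by a factor $1+O(N^{-1/2})$, which is harmless. By the convexity of $\Delta_u$ and the concavity of $G\log(1/G)$, we may then average (\ref{pin2}) over the classes modulo $u^4$ above a class modulo $u$. So (\ref{pin2}) holds for $10u$ times the restriction of $\nu$ to a tenth and a class modulo $u$, with $G$ its mass.

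\noindent For $u=w$ these masses are at most $1+o(1)$ and have average $1$. Hence for some $a$ the three that belong to an aligned triple are all at least $1/2$. We call the corresponding measures $\nu_0,\nu_1,\nu_2$. They satisfy $N'\nu_i\leq10wP^{1/\lambda}e^{2L}\leq e^{3L}$, and (\ref{pin}) is (\ref{pin2}) for the modulus $uw$. \qed

\section{The Level Estimate: Proof of Lemma \ref{level}}

\noindent We fix $i$ and write $\nu=\nu_i$. We also fix an admissible $u\leq Q$ and a class $a$ modulo $u$.

\subsection{Revealing residues at random} For a set $S$ of small primes not dividing $u$, and $y\in\prod_{p\in S}\Z/p\Z$, let
$$\mu_y(x)=\nu^{u,a}(x)\prod_{p\in S}\Big(1+\frac14\varphi_p(x;y_p)\Big)=\nu^{u,a}(x)\prod_{p\in S}\Big(1-\frac{\pi_p(y_p)}4+\frac p41_{x\equiv y_p\,(p)}\Big).$$
This is a positive combination of measures $\nu^{uv,a'}$, where $v$ is a product of primes in $S$. The coefficients sum to $m_S(y)=\prod_{p\in S}(5-\pi_p(y_p))/4$. We have $\E m_S=1$ and $\E m_S^2\leq e^{C\lambda\ell|S|}$. Let $H_S(y)$ be the mass of $\mu_y$, and let $Z_S=\E_yH_S^{1+\theta}$.

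\noindent For $j\geq1$, put $z_j=2^{j-1}M^{10}$ and $\sigma_j=M^2/\sqrt{z_j}$. We choose $S$ at random, including each small prime $p\nmid u$ in $(z_j,2z_j]$ independently with probability $s_p=1-e^{-\sigma_j}\asymp Mt(p)$.

\begin{lemma}\label{chain} We have $\E_S1_{|S|\leq M^8L}Z_S\ll u^\theta$.
\end{lemma}

\begin{proof} Let $|S|\leq M^8L$ and $p\notin S$. If $\pi'_p$ is the density of $\mu_y/H_S(y)$ modulo $p$, then $H_{S\cup\{p\}}=H_S\,(1+(\pi_p'-\pi_p)/4)$. Since $\pi'_p\leq P$, $P^\theta=e$ and $\pi_p\leq2$,
$$0\leq\E\Big(1+\frac{\pi'_p-\pi_p}4\Big)^{1+\theta}-1\ll\E\min\{|\pi'_p-\pi_p|^2,|\pi'_p-\pi_p|\}\ll\E\,\pi'_p\log\frac{\pi'_p}{\pi_p}.$$
We sum over $p$ and apply (\ref{pin}) to the constituents of $\mu_y$, using convexity and concavity as before. This gives
$$\sum_{p\notin S}(Z_{S\cup\{p\}}-Z_S)\ll\E_y\Big[\Gamma H_S^{1+\theta}\Big(1+C\lambda\log u+C\lambda\ell|S|+\log\frac{m_S}{H_S}\Big)+e^{-L/2}H_S^\theta m_S\Big].$$
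By Jensen's inequality,
$$\E H_S^{1+\theta}\log\frac{m_S}{H_S}\leq\frac{Z_S}{1+\theta}\log\frac{\E m_S^{1+\theta}}{Z_S}\leq C\lambda\ell|S|Z_S+1.$$
Also $\E H_S^\theta m_S\leq Z_S+\E m_S^{1+\theta}\leq Z_S+e^{L/2}$. Therefore
\begin{equation}\label{gen}\sum_{p\notin S}(Z_{S\cup\{p\}}-Z_S)\leq C_1\ell\,(1+\lambda\log u+\lambda\ell|S|)(Z_S+1)\end{equation}
for an absolute constant $C_1$, and each summand is nonnegative.

\noindent We now generate $S$ in continuous time, smaller primes first. During $[j-1,j)$, each eligible prime in $(z_j,2z_j]$ joins $S$ at rate $\sigma(\tau)=\sigma_j$. The process ends at time $O(\ell)$. Let
$$\alpha(\tau)=2C_1\lambda\ell^2\int_\tau^\infty\sigma\ll\lambda\ell^2\sigma(\tau),\qquad\phi(\tau)=\E\,1_{|S|\leq M^8L}\,e^{\alpha(\tau)|S|}(Z_S+1).$$
When we differentiate and apply (\ref{gen}), the term $\alpha'|S|$ absorbs the term proportional to $|S|$. What remains is
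$$\phi'/\phi\leq(e^\alpha-1)\sigma_jz_j+2C_1\ell\sigma_j(1+\lambda\log u)\ll\lambda\ell^2M^4+\ell\sigma_j(1+\lambda\log u).$$
The integral of the right side is $o(1+\lambda\log u)$, and $\phi(0)\ll u^{C\lambda}$ by (\ref{pin}). As $\lambda=o(\theta)$, the lemma follows.
\end{proof}

\noindent \textit{Remark.} We used that $\sigma_j^2z_j$ does not grow with $j$. This is where square root cancellation is essential.

\subsection{A moment inequality} We need the following inequality of Rosenthal type. Closely related statements appear in \cite{KLLM} and \cite{KLM}.

\begin{lemma}\label{ros} Let $g=\sum_Ug_U$ be a finite sum of bounded Hilbert space valued functions of independent variables $x_p$, where $g_U$ depends only on $x_U$ and has mean zero in each $x_p$ with $p\in U$. For even $r\geq2$,
$$\E|g|^r\leq\sum_T\E_{x_T}\Big(\sum_{U\supseteq T}(Cr)^{|U|+|T|}\E_{x_{U\setminus T}}|g_U|^2\Big)^{r/2}.$$
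\end{lemma}

\begin{proof} If $b$ is constant and $X$ has mean zero, symmetrization and Bonami's two-point inequality give $\E|b+X|^r\leq\E|b\pm2X|^r\leq\E(|b|^2+4r|X|^2)^{r/2}$, with a random sign. The right side is the $r$th moment of the vector $(b,2\sqrt rX)$, so we may iterate over the variables to get $\E|g|^r\leq\E(\sum_U(4r)^{|U|}|g_U|^2)^{r/2}$.

\noindent Next, if $b,X\geq0$ and $n=r/2$, then $(b+X)^n\leq b^n+enb^{n-1}X$ when $X\leq b/n$, and $b+X\leq rX$ otherwise. Hence $\E(b+X)^n\leq(b+e\E X)^n+\E(rX)^n$. Iterating this over the variables completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{level}} For $(q,u)=1$, let $f_q^{u,a}=\int\varphi_q(x;\cdot)\d\nu^{u,a}(x)$. Define
$$\cE(u,a)^2=\sum_{q\leq Q/u,\ (q,u)=1}t(q)\kappa(q)\|f_q^{u,a}\|_2^2,\qquad\cE=\max_{u\leq Q,\ a}u^{-\theta}\cE(u,a).$$
The function $\varphi_v(x;z)$ is a combination of functions $v'1_{x\equiv z\,(v')}$ with $v'\mid v$, whose coefficients have absolute sum at most $3^{\omega(v)}$. Hence for $(v,u)=1$ and every $z$ modulo $v$,
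\begin{equation}\label{restr}\sum_{q\leq Q/uv,\ (q,uv)=1}t(q)\kappa(q)\|f^{u,a}_{vq}(z,\cdot)\|_2^2\leq\big(3^{\omega(v)}(uv)^\theta\cE\big)^2.\end{equation}
Take $u=1$, average over $z$, multiply by $\kappa(v)$, and sum over the $v$ with set of prime factors $T$. This shows that Lemma \ref{level} follows from $\cE\ll\ell$, which we now prove.

\noindent Fix $u,a$ and write $f_q=f_q^{u,a}$. We split the sum defining $\cE(u,a)^2$ into $O(\ell)$ parts, namely $q^+=1$, for which we set $R=1$, and $R\leq q^+<R^2$ for $R=P,P^2,P^4,\dots$. Fix one part, call its sum $\Sigma$, and let
$$g(S,y,x)=\sum_q\kappa(q)t(q)\prod_{p\mid q,\ p\text{ small}}\frac{4\cdot1_{p\in S}}{s_p}\,f_q(y,x).$$
Here $q$ runs over this part, and $f_q$ is evaluated at $y$ modulo small primes and at $x$ modulo $q^+$. For fixed $S$, the contribution of $q$ to $\E_y\int g\d\mu_y$ is
$$\kappa(q)t(q)\|f_q\|_2^2\prod_{p\mid q,\ p\text{ small}}\frac{1_{p\in S}}{s_p}.$$
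Conditionally on $S$ containing these primes, the expectation of $|S|$ is $O(M^7L)$. By Markov's inequality,
\begin{equation}\label{dual}\Sigma\leq2\,\E_S1_{|S|\leq M^8L}\,\E_y\int g\d\mu_y.\end{equation}

\noindent Let $s$ be the least even integer with $s\geq4/\theta$. If $R=1$, let $r=s$. Otherwise let $r$ be the least even integer with $r\geq s$ and $e^{3L/r}\leq R^\theta$. Then $r\ll L$ and $R^r=N^{o(1)}$. Write $\|g\|_r$ for the norm in $x\in\widehat\Z$, with $S$ and $y$ fixed.

\noindent If $R>1$, then as a function of $x$, $g$ is an orthogonal sum of at most $R^2$ functions, each of period less than $R^2$ and so bounded by $R\|g\|_2$. Each constituent $\nu^{uv,a'}$ of $\mu_y$ is at most $2e^{3L}$ times the uniform probability measure on a progression of length at least $\sqrt N$, whose step is coprime to these periods. Expanding the power, the mean of $g^r$ on that progression is at most $\|g\|_r^r+R^{Cr}N^{-1/2}\|g\|_2^r\leq2\|g\|_r^r$. By H\"older's inequality,
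$$\int g\d\mu_y\ll H_S^{1-1/r}m_S^{1/r}R^\theta\|g\|_r.$$
If $R=1$, then $g$ does not depend on $x$, and the integral is at most $H_S\|g\|_r$. Since $\frac{1-1/r}{1+\theta}+\frac1r+\frac1s\leq1$, in either case (\ref{dual}), H\"older's inequality and Lemma \ref{chain} give
\begin{equation}\label{hold}\Sigma\ll u^\theta R^\theta\big(\E_{S,y}\|g\|_r^s\big)^{1/s}.\end{equation}

\noindent We estimate this mixed norm in two steps. First apply Lemma \ref{ros} with exponent $r$ to the variables $x_p\in\Z_p$ at the large primes. This bounds $\|g\|_r$ by the $\ell^r$ norm, and hence by the $\ell^s$ norm, of the $L^r$ norms of certain square functions indexed by $T$. By the triangle inequality, the square function for $T$ is at most $\sum_vg_v$. Here $v$ has set of prime factors $T$, and $g_v$ is the same square function formed only from those $q$ whose $T$-part is $v$. The function $g_v$ has period $v$, so $\|g_v\|_r^s\leq v\|g_v\|_s^s$. As $\sum_v2^{-\Omega(v)}=1$ for each $T$, we get
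$$\|g\|_r^s\leq\sum_{v=v^+}2^{s\Omega(v)}\,v\,\E_xg_v^s.$$
Each $g_v$ is the norm of a Hilbert space valued function of the independent variables $(1_{p\in S},y_p)$. We apply Lemma \ref{ros} to it with exponent $s$, and merge the resulting set of small primes into $v$. Using $R\leq(vq)^+$, we obtain
\begin{equation}\label{mixed}R^{\theta s}\E_{S,y}\|g\|_r^s\leq\sum_vv^+\beta(v)^s\,\E_z\Big(\sum_q\gamma(q)\|f_{vq}(z,\cdot)\|_2^2\Big)^{s/2},\end{equation}
with $v$ and $q$ as in (\ref{restr}). Here $\beta$ and $\gamma$ are multiplicative, with
\begin{align*}\beta(p)&=Cs\,t(p)/s_p,&\gamma(p)&=Cs\,t(p)^2/s_p&&(p\text{ small}),\\
\beta(p^e)&=Cr\,t(p)2^ep^{e\theta}\kappa(p^e),&\gamma(p^e)&=Cr\,t(p)^2p^{2e\theta}\kappa(p^e)^2&&(p\text{ large}).\end{align*}
We have $s\,t(p)/s_p\ll\ell/M$ for small $p$, and $r\,t(p)\ll1/M$ for large $p$. Therefore
$$\gamma(p^e)\leq\tfrac12t(p)\kappa(p^e)\qquad\text{and}\qquad3p^{e\theta}\beta(p^e)\leq\tfrac13\kappa(p^e)^{1/2}.$$
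Since $s\geq4\log P$, the second inequality implies that $v^+(3^{\omega(v)}v^\theta\beta(v))^s\leq2^{-\omega(v)}t(v)\kappa(v)$. Bounding all but one of the $s/2$ factors in (\ref{mixed}) by (\ref{restr}), we see that the right side of (\ref{mixed}) is at most
$$(u^\theta\cE)^{s-2}\sum_{v,q}2^{-\omega(vq)}t(vq)\kappa(vq)\|f_{vq}\|_2^2=(u^\theta\cE)^{s-2}\cE(u,a)^2\leq(u^\theta\cE)^s.$$
By (\ref{hold}), $\Sigma\ll u^{2\theta}\cE$. Summing over the parts and maximizing over $u$ and $a$ gives $\cE^2\ll\ell\cE$, as required. \qed

\appendix

\section{Exponential Sum Estimates: Proof of Lemma \ref{circle}}\label{apx}

\noindent Here we write $N$ in place of $N'$, keeping all other parameters fixed, and we put $B=e^{M^4L}$.

\subsection{Weights} The map $\Phi$ is a diffeomorphism from $\{m>n>0\}$ onto $\{z_2>z_1>0\}$. Fix a smooth function $\chi$, compactly supported in the latter region, with $\chi=1$ on $[0.3,0.5]\times[0.8,1]$. Let $\psi=(\chi\circ\Phi)|\det\Phi'|$.

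\noindent Let $W_I$ and $W_J$ be the products of the primes in $I$ and $J$, and let $W=W_IW_J\leq e^{C\ell k}$. Then $W_I\asymp W_J\asymp\sqrt W$. We set
$$m=W_Im_0,\qquad n=W_Jn_0,\qquad1\leq m_0,n_0\leq H=\lceil CN^{1/4}W^{-1/2}\rceil.$$
Let $\cA$ be the set of $(m_0,n_0)\in\widehat\Z^2$ such that $(m,n)\in\cA_p$ for all $p$. Its measure $\delta$ is at least $e^{-L/2}$. We define
$$\omega_{I,J}(m_0,n_0)=\frac{H^2W}{\delta\sqrt N}\,\psi\Big(\frac m{N^{1/4}},\frac n{N^{1/4}}\Big)1_\cA(m_0,n_0),\qquad\cS(\alpha,\beta)=\E_{I,J}\E_{m_0,n_0}\,\omega_{I,J}\,e(\alpha F_1^2+\beta F_2^2),$$
so that $|\omega_{I,J}|\leq e^L$. Since the $\mu_i$ are aligned and $A'$ has no square triangle, orthogonality gives
\begin{equation}\label{zero}0=N^2\int_0^1\!\!\int_0^1\widehat{\mu_0}(-\alpha-\beta)\widehat{\mu_1}(\alpha)\widehat{\mu_2}(\beta)\cS(\alpha,\beta)\d\alpha\d\beta.\end{equation}

\noindent Let $Q^{-10}\leq\epsilon\leq2^{-k}$. Both on $[1,H]^2$ and on $\widehat\Z^2$, the function $1_\cA$ is within $\epsilon^2$ in mean of a combination of indicators of residue classes, whose moduli and sum of absolute coefficients are at most $\epsilon^{-C\ell}$. Indeed, the conditions at the tiny primes have modulus $e^{O(M^{10})}$. Each other prime up to $3P^{10}$ excludes a proportion $O(1/p)$ of the classes, and for these we use the Bonferroni inequalities with $C\log(1/\epsilon)$ prime factors. The remaining primes only require $p\nmid\gcd(m_0,n_0)$, which we detect by M\"obius inversion truncated at $\epsilon^{-3}$. The same holds for the intersection of two such sets $\cA$.

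\begin{lemma}\label{weyl} Let $\omega$ be $\omega_{I,J}$, or a product of two such weights with the same $W$. Let $\phi$ be a real polynomial of degree at most $4$, and let $\vartheta$ be its coefficient of $m_0^4$ or of $m_0^2n_0^2$. If $|\E_{m_0,n_0}\omega\,e(\phi)|\geq e^{2L}\epsilon$, then $\|q\vartheta\|\leq\epsilon^{-C\ell}H^{-4}$ for some natural number $q\leq\epsilon^{-C\ell}$.
\end{lemma}

\begin{proof} By the approximation above and partial summation, the unweighted sum over some box in some residue class, of modulus at most $\epsilon^{-C\ell}$, is at least $\epsilon^{C\ell}H^2$ in size. Parametrizing the class multiplies $\vartheta$ by the fourth power of the modulus.

\noindent We use two standard forms of Weyl's inequality \cite[Proposition 4.3 and Lemma 4.5]{GT} for a real polynomial $\sum_{j\leq4}a_jn^j$ on $[1,Y]$, where $0<\eta<1/2$ and $Y\geq\eta^{-C}$. If its exponential sum has size at least $\eta Y$, then some $q\leq\eta^{-C}$ has $\|qa_j\|\leq\eta^{-C}Y^{-j}$ for all $j\geq1$. If at least $\eta Y$ of its values lie modulo $1$ in an interval of length $\eta'\leq\eta/2$, then the same holds with the bound $\eta'\eta^{-C}Y^{-j}$.

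\noindent Apply the first statement in the first variable, for each value of the second at which the sum is large, and pigeonhole the value of $q$. This settles the case of $m_0^4$. For $m_0^2n_0^2$, apply the second statement to $q$ times the quadratic coefficient, viewed as a polynomial in the second variable.
\end{proof}

\subsection{The minor arcs} Let $\mathcal R(Q)$ be the set of rationals modulo $1$ with denominator $q_1q_2$, where $q_1\leq Q$ has only tiny prime factors and $q_2\leq Q$ has none. Let $\mathfrak M(Q)$ be the union of the arcs of radius $Q/N$ about these points. It has measure at most $2Q^5/N$.

\noindent Let $F$ be the function on $\Z$ with $\widehat F=\widehat{\mu_2}$ off $\mathfrak M(Q)$ and $\widehat F=0$ on it. Fix $W$. The purpose of $I$ and $J$ is that $F_1=2Wm_0n_0$ does not depend on the splitting of $W$, while $F_2$ does. The contribution to (\ref{zero}) of $\beta\notin\mathfrak M(Q)$, for this $W$, is therefore at most
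$$B^2\sum_{x\leq N}\E_{m_0,n_0}\Big|\E_{I,J}\,\omega_{I,J}F(x+F_2^2)\Big|,$$
where we now average over the splittings. We apply Cauchy--Schwarz, expand the square, and use Plancherel's identity in $x$. Two splittings $(I,J)$ and $(I',J')$ coincide with probability at most $2^{-k}$. If they differ, the resulting phase has $m_0^4$ coefficient $\beta(W_I^4-W_{I'}^4)$. Lemma \ref{weyl} with $\epsilon=2^{-k}$ bounds its weighted average by $e^{2L}2^{-k}$, since $\beta\notin\mathfrak M(Q)$ and $W^42^{C\ell k}\leq Q$. As $\sum_x|F(x)|^2\leq B^2/N$, the contribution is $O(B^3e^L2^{-k/2})$.

\noindent Next let $Q'=Q^M$. The phase in $\cS$ has coefficients $\beta W_I^4$ and $(4\alpha+2\beta)W^2$. So Lemma \ref{weyl} with $\epsilon=Q^{-10}$ gives $|\cS(\alpha,\beta)|\leq e^{2L}Q^{-10}$ for $\alpha\notin\mathfrak M(Q')$. We also have
\begin{equation}\label{planch}|\widehat{\mu_2}(\beta)|\int_0^1|\widehat{\mu_0}(-\alpha-\beta)\widehat{\mu_1}(\alpha)|\d\alpha\leq B^3/N.\end{equation}
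Hence the region $\beta\in\mathfrak M(Q)$, $\alpha\notin\mathfrak M(Q')$ contributes $O(Q^{-4})$.

\subsection{The major arcs} Let $\xi\in\mathcal R(Q')$, $\eta\in\mathcal R(Q)$, $|\alpha|\leq Q'/N$ and $|\beta|\leq Q/N$. We approximate $1_\cA$ with $\epsilon=Q^{-10}$, and replace the sum over each residue class by an integral. All moduli are $N^{o(1)}$, so
$$\cS(\xi+\alpha,\eta+\beta)=\mathfrak S(\xi,\eta)\int_{\R^2}\chi(z)e(N\alpha z_1+N\beta z_2)\d z+O(Q^{-10}),$$
where $\mathfrak S(\xi,\eta)$ is the mean of $e(\xi F_1^2+\eta F_2^2)$ over $I,J$ and $(m,n)\in\prod_p\cA_p$. The integral decays rapidly. We may thus extend the $\beta$ integration to $\R$, using (\ref{planch}), and then the $\alpha$ integration, estimating trivially, at a total cost $O(Q^{-4})$. On the supports of the $\mu_i$ we have $\chi((x_1-x_0)/N,(x_2-x_0)/N)=1$, so by Fourier inversion the main term is
$$\sum_{\xi\in\mathcal R(Q')}\sum_{\eta\in\mathcal R(Q)}\mathfrak S(\xi,\eta)\widehat{\mu_0}(-\xi-\eta)\widehat{\mu_1}(\xi)\widehat{\mu_2}(\eta).$$

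\noindent By the choice of $\cA_p$ at the tiny primes, only tiny parts of the denominators which divide $w$ occur. By alignment, the sum over these parts gives a factor $w^2$. What remains is $\sum_dX_d(f_0,f_1,f_2)$, where $f_0,f_1,f_2$ are the Fourier series of $\mu_0,\mu_1,\mu_2$ truncated at denominators $QQ'$, $Q'$ and $Q$ respectively. The terms with $d\leq Q$ equal $X_d(\mu_0,\mu_1,\mu_2)$, and by Lemma \ref{crude} the others total $O(Q^{-\theta}e^{CM^2L}B^3)$. We conclude from (\ref{zero}) that
$$\sum_{d\leq Q}X_d(\mu_0,\mu_1,\mu_2)\ll B^3e^L2^{-k/2}+Q^{-4}+Q^{-\theta}e^{CM^2L}B^3=o(e^{-M^4L}),$$
which proves Lemma \ref{circle}. \qed

\begin{thebibliography}{99}
\setlength{\parskip}{0pt}
\bibitem{BPPS} A. Balog, J. Pelik\'an, J. Pintz, E. Szemer\'edi, \textit{Difference sets without $\kappa$th powers}, Acta Math. Hungar. 65 (1994), 165--187.
\bibitem{Beh} F. A. Behrend, \textit{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946), 331--332.
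\bibitem{BL} V. Bergelson, A. Leibman, \textit{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996), 725--753.
\bibitem{BM} T. F. Bloom, J. Maynard, \textit{A new upper bound for sets with no square differences}, Compos. Math. 158 (2022), 1777--1798.
\bibitem{Furst} H. Furstenberg, \textit{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Analyse Math. 31 (1977), 204--256.
\bibitem{GS} B. Green, M. Sawhney, \textit{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem{GT} B. Green, T. Tao, \textit{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long, D. Minzer, \textit{Hypercontractivity for global functions and sharp thresholds}, J. Amer. Math. Soc. 37 (2024), 245--279.
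\bibitem{KLM} N. Keller, N. Lifshitz, O. Marcus, \textit{Sharp hypercontractivity for global functions}, arXiv:2307.01356.
\bibitem{Kra} D. Krachun, \textit{Square-difference-free sets beyond the three-quarter barrier}, arXiv:2608.01325.
\bibitem{LR} N. Lyall, A. Rice, \textit{Difference sets and polynomials}, arXiv:1504.04904.
\bibitem{Mont} A. Montanari, \textit{Estimating random variables from random sparse observations}, European Trans. Telecommun. 19 (2008), 385--403.
\bibitem{OAI} OpenAI, \textit{A power saving for square-difference-free sets}, preprint (2026), github.com/openai/math.
\bibitem{Pel} S. Peluse, \textit{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020), e16.
\bibitem{PSS} J. Pintz, W. L. Steiger, E. Szemer\'edi, \textit{On sets of natural numbers whose difference set contains no squares}, J. London Math. Soc. 37 (1988), 219--231.
\bibitem{Pren} S. Prendiville, \textit{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. (2017), no. 5.
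\bibitem{RT} P. Raghavendra, N. Tan, \textit{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA (2012), 373--387.
\bibitem{Sark} A. S\'ark\"ozy, \textit{On difference sets of sequences of integers I}, Acta Math. Acad. Sci. Hungar. 31 (1978), 125--149.
\bibitem{SW} X. Shao, M. Wang, \textit{Quantitative bounds in a popular polynomial Szemer\'edi theorem}, preprint (2025).
\end{thebibliography}

\end{document}
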